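\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\cC}{\mathscr C}
\newcommand{\cT}{\mathcal T}
\newcommand{\QC}{\mathcal{QC}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dsph}{d_{\mathbb S}}

\begin{document}

\title[Quasicircles are determined by their gluing maps]{A quasicircle is determined by the induced metric on its convex hull in hyperbolic and anti de Sitter geometry}
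\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonsante, Danciger, Maloni and Schlenker showed that every quasisymmetric homeomorphism of the circle is the gluing map between the two boundary components of the convex hull of a quasicircle, or between the two surfaces of constant curvature $K$ that span it. We prove that the quasicircle is unique. This holds for every admissible $K$, for induced metrics and for third fundamental forms, in hyperbolic and in anti de Sitter space. For induced metrics it follows from two rigidity theorems for convex sets whose boundary has no assumed regularity, proved by a fixed point count. As a consequence we obtain uniqueness in Mess's conjecture on the induced metric on the boundary of the convex core of a globally hyperbolic anti de Sitter spacetime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rigidity of convex subsets of $\HH^3$}
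By a theorem of Pogorelov \cite{Pog}, the path metric on the boundary of a compact convex body in $\HH^3$ determines the body up to isometry. For unbounded convex sets this metric carries too little information. For example, the convex hull of any Jordan curve $C\subset\CP^1$ is bounded by two copies of the hyperbolic plane. Bonsante, Danciger, Maloni and Schlenker \cite{BDMS} supplemented the metric with a \emph{gluing map}, which describes how the two planes are matched along $C$. They proved six existence theorems, each saying that every quasisymmetric homeomorphism is a gluing map of a certain kind, and they left uniqueness open (see also \cite{Sch20}). We prove uniqueness in all six cases.

\subsection{Quasicircles in $\CP^1$ and their gluing maps}
An oriented Jordan curve is \emph{normalized} if it passes through $0,1,\infty$ in this order, and a homeomorphism of $\RP^1$ is normalized if it fixes these points. Write $\QC$ for the set of normalized quasicircles and $\cT$ for the set of normalized quasisymmetric homeomorphisms.

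For $K\in(-1,0)$, a Jordan curve $C$ is spanned by exactly two properly embedded surfaces $S^\pm_K(C)$ of constant curvature $K$. They bound a convex set $\cC_K(C)$. For $K=-1$, let $\cC_K(C)$ be the convex hull of $C$ and let $S_K^\pm(C)$ be its two sides. Let $\HH^{2\pm}_K$ be the upper and lower half-planes with their complete conformal metrics of curvature $K$. If $C$ is normalized, there are unique isometries $V^\pm_{C,K}\colon\HH^{2\pm}_K\to S_K^\pm(C)$ whose boundary values $\partial V^\pm_{C,K}\colon\RP^1\to C$ fix $0,1,\infty$. The gluing map is
\[
\Phi_{C,K}=(\partial V^-_{C,K})^{-1}\circ\partial V^+_{C,K}.
\]

\begin{introthm}\label{A}
For every $K\in[-1,0)$, the map $\Phi_{\cdot,K}\colon\QC\to\cT$ is a bijection.
\end{introthm}

Surjectivity is \cite[Theorems A and B]{BDMS}. Injectivity was known among curves invariant under quasifuchsian representations of a closed surface group. For $K>-1$ this is due to Schlenker \cite{Sch06}. For $K=-1$ it is Thurston's conjecture, recently proved by Dular and Schlenker \cite{DS}. Both proofs use the compactness of the quotient.

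We deduce Theorem~\ref{A} from a statement about arbitrary convex sets. For a closed convex set $\cC_i\subset\HH^3$ with nonempty interior, let $\Lambda_i\subset\CP^1$ be its ideal boundary. Then $\Sigma_i=\partial\cC_i\cup\Lambda_i$ is a topological sphere.

\begin{introthm}\label{B}
Let $f\colon\Sigma_0\to\Sigma_1$ be a homeomorphism that maps $\partial\cC_0$ onto $\partial\cC_1$ and preserves the lengths of paths in $\partial\cC_0$. Suppose that the graph of $f|_{\Lambda_0}$ has zero two-dimensional Hausdorff measure in $\CP^1\times\CP^1$. Then $f$ is the restriction of an isometry of $\HH^3$.
\end{introthm}

When $\Lambda_0$ is empty this is Pogorelov's theorem, which we do not use. Luo, Luo and Rao \cite{LLR} extended that theorem to ideal boundaries of zero length, and Zhao \cite{Zha} allowed round disks as well. They need not assume that $f$ extends to infinity, but their results do not apply to Jordan curves.

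The condition on the graph holds whenever $\Lambda_0$ has zero area and $f|_{\Lambda_0}$ is the restriction of a quasiconformal map. Here zero area cannot be dropped: every Jordan curve of positive area shares its gluing map with a different quasiconformal image of itself (Proposition~\ref{sharp}).

\subsection{Third fundamental forms of $K$-surfaces in $\HH^3$}
For $K\in(-1,0)$, the third fundamental form of $S^\pm_K(C)$ is a complete metric of constant curvature $K/(K+1)$. Using it in place of the induced metric gives normalized isometries $V^{*\pm}_{C,K}$ and a gluing map $\Phi^*_{C,K}$.

\begin{introthm}\label{C}
For every $K\in(-1,0)$, the map $\Phi^*_{\cdot,K}\colon\QC\to\cT$ is a bijection.
\end{introthm}

Surjectivity is \cite[Theorem C]{BDMS}, and the quasifuchsian case of injectivity is in \cite{Sch06}.

\subsection{Quasicircles in $\Ein^{1,1}$ and their gluing maps}
The ideal boundary of $\AdS^3$ is $\Ein^{1,1}=\RP^1\times\RP^1$. An \emph{acausal meridian} is the graph of an orientation-preserving homeomorphism of $\RP^1$. Let $\QC(\Ein^{1,1})$ be the set of graphs of elements of $\cT$. Such a curve $C$ is spanned by a future and a past convex surface of curvature $K$ for each $K<-1$, and by the two sides of its convex hull for $K=-1$. As above, their induced metrics define a gluing map $\Psi_{C,K}$. For $K<-1$, their third fundamental forms define a gluing map $\Psi^*_{C,K}$.

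\begin{introthm}\label{D}
The maps $\Psi_{\cdot,K}$, for $K\le-1$, and $\Psi^*_{\cdot,K}$, for $K<-1$, are bijections from $\QC(\Ein^{1,1})$ to $\cT$.
\end{introthm}

Surjectivity is \cite[Theorems D, E and F]{BDMS}. Injectivity again follows from a general statement, which this time needs no condition on the size of the curve. Call a closed properly convex set $\cC\subset\AdS^3$ \emph{admissible} if it has nonempty interior and its boundary consists of a future disk $S^+$ and a past disk $S^-$, both spanning the same acausal meridian $C$ and having only spacelike support planes. The \emph{sheets} $S^\pm$ need not be smooth or complete. Put $\Sigma=S^+\cup C\cup S^-$.

\begin{introthm}\label{E}
Let $\cC_0,\cC_1\subset\AdS^3$ be admissible. Let $f\colon\Sigma_0\to\Sigma_1$ be a homeomorphism that restricts to isometries $S_0^\pm\to S_1^\pm$ of the induced path metrics and to an orientation-preserving map $C_0\to C_1$. Then $f$ is the restriction of an isometry of $\AdS^3$.
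\end{introthm}

\subsection{Compact quotients}
Mess \cite{Mes} conjectured that every pair of hyperbolic metrics on a closed surface of genus at least two is induced on the boundary of the convex core of a unique globally hyperbolic maximal compact (GHMC) anti de Sitter spacetime. Diallo \cite{Dia} proved existence. Prosanov, Schlenker and Smith \cite{PSS} recently proved uniqueness for domains with smooth, strongly convex boundary, and deduced Mess's companion conjecture on bending laminations. To our knowledge, uniqueness for the induced metric on the convex core has remained open.

\begin{introcor}\label{F}
\begin{enumerate}
\item A marked GHMC anti de Sitter spacetime is determined by the two marked metrics on the boundary of its convex core. Thus Mess's conjecture holds. The same is true for any compact convex domain bounded by two disjoint spacelike Cauchy surfaces.
\item Let $M_0,M_1$ be compact oriented hyperbolic three-manifolds with nonempty convex boundary, of any regularity. An orientation-preserving homeomorphism $M_0\to M_1$ that preserves lengths of paths in the boundary agrees on the boundary with an isometry.
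\end{enumerate}
\end{introcor}

Part (2) was known for smooth strictly convex boundaries \cite{Sch06}, for convex cores \cite{DS}, and in the Fuchsian setting \cite{Pro}, among other cases.

\subsection{The method}
Call a point $z$ \emph{aligned} if $f(z)$ lies on a normal ray leaving $\cC_0$ at $z$, or if $z$ lies on a normal ray leaving $\cC_1$ at $f(z)$. An aligned point is a fixed point of a contraction, so it has index $1$. A degree computation then shows that there are exactly two aligned points when $\cC_0$ and $\cC_1$ are in generic position. On the other hand, if $f$ is not a congruence, we find an open set of positions with at least three. In $\AdS^3$, normal geodesics focus, and we replace them with the trajectories of a contracting flow.

Proving rigidity by producing three fixed points of positive index is an idea familiar from the work of He and Schramm \cite{HS} on circle domains. The closest precedent is the infinitesimal rigidity proof in \cite{PSS}. It recasts an argument of Vekua \cite{Vek} as a Poincar\'e--Hopf count, and it uses genericity to keep zeros away from the limit curve. Our count compares two convex sets directly. It therefore needs no deformation space, no group action, and, for induced metrics, no regularity.

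\section{Preliminaries I: Convex sets in $\HH^3$ and generic position}

Until Section~\ref{sec:III} we use the projective model of $\HH^3$ as the unit ball of $\R^3$, with Euclidean norm $|\cdot|$ and hyperbolic distance $d$. We write $G=\PSL(2,\C)$.

\subsection{The nearest point retraction}
Let $\cC$ be closed and convex with nonempty interior. Its closure $\overline{\cC}$ is a Euclidean convex body with boundary $\Sigma=\partial\cC\cup\Lambda$, and we orient $\Sigma$ as this boundary. The nearest point retraction extends continuously to $r\colon\overline{\HH^3}\to\overline{\cC}$. We use two standard facts \cite[Chapter 1]{EM}.
\begin{itemize}
\item[(R1)] If $z\in\Lambda$, then $r^{-1}(z)=\{z\}$. If $z\in\partial\cC$, then $r^{-1}(z)$ is the union of the \emph{normal rays} at $z$, with their endpoints. These are the geodesic rays along the outward unit normals of the support planes at $z$. These normals form a connected set, and the distance to any point of $\cC$ increases strictly along each ray.
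\item[(R2)] If a path stays at distance at least $t\ge0$ from $\cC$, then $r$ multiplies its length by at most $1/\cosh t$.
\end{itemize}

\subsection{Generic position}
Let $\mathcal H^n$ denote $n$-dimensional Hausdorff measure.

\begin{lemma}\label{generic}
Let a Lie group $G$ act smoothly and transitively on an $n$-manifold $M$. Let $f$ be a map from a subset of $M$ to $M$ whose graph is $\mathcal H^n$-null. Then $gf$ has no fixed point for almost every $g\in G$.
\end{lemma}

\begin{proof}
The map $(g,w)\mapsto(gw,w)$ is a submersion $G\times M\to M\times M$ whose fibers have dimension $\dim G-n$. So the preimage of the graph is $\mathcal H^{\dim G}$-null. Its projection to $G$ is the set of $g$ for which $gf$ has a fixed point.
\end{proof}

In particular the lemma applies to a locally Lipschitz map defined on a Lipschitz surface in a three-manifold, and to a map with rectifiable graph defined on a curve in a surface.

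\begin{lemma}\label{null}
If $w$ is a quasiconformal homeomorphism of $\CP^1$ and $\Lambda$ is a compact set of zero area, then the graph of $w|_\Lambda$ is $\mathcal H^2$-null.
\end{lemma}

\begin{proof}
We may assume that $w(\infty)=\infty$ and $\Lambda\subset\C$. The map $w$ preserves sets of zero area, and $(\operatorname{diam}wQ)^2\le c\operatorname{area}(wQ)$ for all squares $Q$, with $c$ independent of $Q$ \cite[Chapter 3]{AIM}. Let $U_\epsilon$ be the union of the squares of an $\epsilon$-grid that meet $\Lambda$. The graphs of $w$ over these squares have squared diameters summing to at most $2\operatorname{area}U_\epsilon+c\operatorname{area}wU_\epsilon$. This tends to $0$ with $\epsilon$.
\end{proof}

\subsection{Boundary values of the isometries}
Let $U_C^\pm$ be the normalized Riemann maps from the two half-planes onto the components of $\CP^1\setminus C$. By \cite[Proposition 3.14]{BDMS}, for every normalized Jordan curve $C$ the maps $V^\pm_{C,K}$ extend to homeomorphisms onto $S^\pm_K(C)\cup C$, and
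\begin{equation}\label{comparison}
c^\pm_C=(\partial V^\pm_{C,K})^{-1}\circ\partial U^\pm_C
\end{equation}
is quasisymmetric with a constant depending only on $K$. For quasicircles, the same holds for $V^{*\pm}_{C,K}$ by \cite[Section 5]{BDMS}.

\begin{lemma}\label{qcnull}
If $C_0,C_1\in\QC$, then $\partial V^+_{C_1,K}\circ(\partial V^+_{C_0,K})^{-1}$ has $\mathcal H^2$-null graph. The same holds with $V^*$ in place of $V$.
\end{lemma}

\begin{proof}
The map has the form $\partial U^+_{C_1}\circ q\circ(\partial U^+_{C_0})^{-1}$ with $q$ quasisymmetric. Each factor extends to a quasiconformal homeomorphism of $\CP^1$, and $C_0$ has zero area. Apply Lemma~\ref{null}.
\end{proof}

\section{Aligned points in hyperbolic geometry}

In this section $f$ is as in Theorem~\ref{B} and preserves orientation. We write $r_i$ for the retraction onto $\overline{\cC_i}$. The hypotheses also hold for $f^{-1}$, and for $gf\colon\Sigma_0\to g\Sigma_1$ whenever $g\in G$.

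\begin{defi}
Let $z\in\partial\cC_0$ with $f(z)\ne z$. We call $z$ \emph{outer} if $r_0(f(z))=z$, \emph{inner} if $r_1(z)=f(z)$, and \emph{aligned} if it is outer or inner.
\end{defi}

Thus $z$ is inner for $f$ exactly when $f(z)$ is outer for $f^{-1}$. The two results of this section are the following.

\begin{prop}\label{count}
If $f$ has no fixed point in $\Sigma_0$, then the number of outer points plus the number of inner points is $2$.
\end{prop}

\begin{prop}\label{three}
If $d(f(x),f(y))>d(x,y)$ for some $x,y\in\partial\cC_0$, then $gf$ has three distinct aligned points for some $g\in G$.
\end{prop}

\subsection{Contraction near an aligned point}

\begin{lemma}\label{contract}
If $x$ is outer, then $F=f\circ r_0$ is a strict contraction on a ball centered at its fixed point $f(x)$. If $x$ is aligned and $U$ is a neighborhood of $x$, then $gf$ has an aligned point in $U$ for all $g$ near the identity.
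\end{lemma}

\begin{proof}
Take a small closed ball around $f(x)$, at distance $t>0$ from $\cC_0$. Apply (R2) to the segments in this ball. Since $f$ preserves lengths, $F$ is $(1/\cosh t)$-Lipschitz there. For $g$ near the identity, $gF$ maps the ball into itself and so has a fixed point $p$. Then $r_0(p)$ is outer for $gf$. For inner points, apply this to $f^{-1}$.
\end{proof}

\subsection{Counting aligned points}

\begin{proof}[Proof of Proposition~\ref{count}]
Extend $r_0$ to $\R^3$ by first projecting radially onto the closed unit ball. Let $W$ be the closed region between $\Sigma_0$ and the sphere of radius $2$. Then $F=f\circ r_0$ is a continuous map $W\to\Sigma_1$.

Suppose that $F(p)=p$, and put $z=r_0(p)$. Then $p=f(z)\ne z$, so $z\notin\Lambda_0$ by (R1). Hence $z$ is outer and $p\in\HH^3\setminus\cC_0$. Conversely, every outer point $z$ gives a fixed point $f(z)$ of $F$. By Lemma~\ref{contract}, $F$ maps small hyperbolic balls around such a point into their interiors. These balls are convex in $\R^3$. So each zero of $\id-F$ is isolated, lies in the interior of $W$, and has local degree $1$.

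On the sphere of radius $2$, the map $\id-F$ has degree $1$. On $\Sigma_0$ it equals $\id-f$. Let $m$ be the degree of $\id-f\colon\Sigma_0\to\R^3\setminus\{0\}$. It follows that there are $1-m$ outer points.

Now apply this to $f^{-1}$. Since $f$ preserves orientation, $\id-f^{-1}$ has the same degree on $\Sigma_1$ as $f-\id$ has on $\Sigma_0$. This degree is $-m$, because the antipodal map of the two-sphere has degree $-1$. So there are $1+m$ inner points.
\end{proof}

\subsection{Producing three aligned points}

\begin{proof}[Proof of Proposition~\ref{three}]
\emph{Step 1: two outer points.} Choose normal rays at $x$ and $y$. They have distinct ideal endpoints by (R1), so they diverge. Hence they contain points $p,q\notin\cC_0$ with $d(p,q)=d(f(x),f(y))$. After composing $f$ with an element of $G$, we have $f(x)=p$ and $f(y)=q$. Then $x$ and $y$ are outer, and they remain outer when $f$ is composed with any rotation about the line $pq$.

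The segment $[p,q]$ meets the interior of $\cC_0$. Otherwise $f\circ r_0$ would map it to a path from $p$ to $q$, and by (R2) this path would be shorter than $d(p,q)$. Choose coordinates in which the origin lies in $[p,q]\cap\operatorname{int}\cC_0$, with $p$ on the positive vertical axis and $q$ on the negative one. The origin also lies in $\cC_1$. So $|\cdot|$ increases strictly along the normal rays of both sets.

\emph{Step 2: a third candidate.} Consider the compact set
\[
\mathcal Z=\bigl\{(z,m_0,m_1)\in\Sigma_0\times\overline{\HH^3}\times\overline{\HH^3}:\
r_0(m_0)=z,\ r_1(m_1)=f(z),\ |m_0|=|m_1|=\max(|z|,|f(z)|)\bigr\}.
\]
By (R1), the fibers of $\mathcal Z\to\Sigma_0$ are nonempty and connected. Hence the part of $\mathcal Z$ over $\Sigma_0\setminus\{x,y\}$ is connected. Each triple satisfies $m_0=z$ or $m_1=f(z)$. This has the following consequence.
\begin{itemize}
\item[($*$)] If $z\in\partial\cC_0$ and $g\in G$ takes $m_1$ to $m_0$, then $z$ is aligned or fixed for $gf$.
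\end{itemize}

Let $z\ne x$ be close to $x$. Since $|p|>|x|$, we have $m_1=f(z)=F(m_0)$, and $m_1$ is close to $p$. Also $m_0\ne p$, because $r_0(m_0)\neq x$. We claim that $d(m_0,p)>d(m_1,p)$. If $m_0$ lies in the ball of Lemma~\ref{contract}, this is the contraction property. If it does not, the claim is clear. As $|m_0|=|m_1|$, it follows that $m_0$ is strictly lower than $m_1$.

The same argument with $q$ shows that $m_0$ is strictly higher than $m_1$ when $z\ne y$ is close to $y$. By connectedness, some triple with $z\ne x,y$ has $m_0$ and $m_1$ at the same height. Compose $f$ with a rotation about the vertical axis so that $m_0=m_1$ for this triple.

\emph{Step 3: perturbation.} If $z\in\partial\cC_0$, it is now aligned or fixed, by ($*$). Suppose instead that $z\in\Lambda_0$, so that $m_0=m_1=z=f(z)$. As $\Lambda_0$ has zero area, there are points $z_n\in\partial\cC_0$ tending to $z$. Triples of $\mathcal Z$ over them converge to $(z,z,z)$. So there are rotations $g_n\to\id$ about the origin to which ($*$) applies, and $z_n$ is aligned or fixed for $g_nf$.

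Finally, a fixed point in $\partial\cC_0$ becomes outer after a small translation along one of its normal rays. By Lemma~\ref{contract}, these small perturbations leave aligned points near $x$ and near $y$.
\end{proof}

\section{Proofs of Theorems~\ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem~\ref{B}]
Composing with a reflection if necessary, we assume that $f$ preserves orientation. Suppose that $f$ changes the distance in $\HH^3$ between two points of $\partial\cC_0$. Replacing $f$ by $f^{-1}$ if necessary, we assume that it increases this distance. By Proposition~\ref{three} and Lemma~\ref{contract}, $gf$ has at least three aligned points for all $g$ in a nonempty open subset of $G$.

The surface $\partial\cC_0$ is locally a Lipschitz graph, and $f$ is locally Lipschitz on it because it preserves lengths. So Lemma~\ref{generic}, applied in $\HH^3$ and in $\CP^1$, shows that $gf$ has no fixed point in $\Sigma_0$ for almost every $g$. This contradicts Proposition~\ref{count}.

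Therefore $f$ preserves distances on $\partial\cC_0$, and so it agrees there with an isometry of $\HH^3$. By continuity the two maps agree on $\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Suppose that $\Phi_{C_0,K}=\Phi_{C_1,K}$. This says exactly that the two isometries
\begin{equation}\label{deff}
V^\pm_{C_1,K}\circ(V^\pm_{C_0,K})^{-1}
\end{equation}
have the same boundary values on $C_0$. If both sets $\cC_K(C_i)$ have nonempty interior, we obtain an orientation-preserving homeomorphism $f\colon\Sigma_0\to\Sigma_1$. By Lemma~\ref{qcnull} and Theorem~\ref{B}, it is the restriction of an element of $G$. This element fixes $0,1,\infty$, so $C_0=C_1$.

In the remaining case, $K=-1$ and one of the curves, say $C_0$, is $\RP^1$. Then $\Phi_{C_1,-1}=\id$. If $C_1$ were not round, the maps $V^\mp_{C_1,-1}\circ(V^\pm_{C_1,-1})^{-1}$ would define an involution of $\Sigma_1$ that exchanges the two sides and fixes $C_1$ pointwise. By Theorem~\ref{B}, it would extend to a nontrivial isometry. But a nontrivial isometry cannot fix a non-round Jordan curve pointwise. So $C_1=\RP^1$.
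\end{proof}

\section{The third fundamental form and Theorem~\ref{C}}\label{sec:III}

We identify a point $p\in\R^3$ satisfying $|p|>1$ with the plane $\{m:p\cdot m=1\}$ of $\HH^3$. This makes the exterior of the unit ball an affine chart of de Sitter space $\dS^3$. Along a timelike curve in this chart, the caps $\{m\in\partial\HH^3:p\cdot m\ge1\}$ are nested.

Suppose that $\cC$ contains the origin in its interior, and let $h$ be the Euclidean support function of $\overline{\cC}$. The \emph{dual surface} is $\Sigma^*=\{h=1\}$. Where $\partial\cC$ is smooth with positive definite second fundamental form, the dual surface is smooth and spacelike, and its induced metric is the third fundamental form of $\partial\cC$. For a suitable unit normal $n$, its shape operator $B=dn$ is positive definite, and its curvature is $1-\det B$.

For $\cC=\cC_K(C)$, the duality map extends continuously by the identity on $C$ \cite[Section 5]{BDMS}. The extension embeds the sphere $\Sigma$ in the sphere $\Sigma^*$, so it is onto. Thus $\Sigma^*$ consists of $C$ and the duals of the two $K$-surfaces.

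Given two convex sets containing the origin in their interiors, put $h_t=(1-t)h_0+th_1$ and $\Sigma_t^*=\{h_t=1\}$. Let $\pi\colon\Sigma_0^*\to\Sigma_1^*$ be the map obtained by following the orthogonal trajectories of this family in $\dS^3$, wherever it is smooth.

\begin{lemma}\label{pencil}
Suppose that both sets are compact, with smooth boundaries whose second fundamental forms are positive definite. Then $\pi$ is an orientation-preserving diffeomorphism. If $\pi(p)\ne p$, then a timelike curve joins $p$ to $\pi(p)$, and $d_p\pi$ is a strict contraction or a strict expansion.
\end{lemma}

\begin{proof}
Each $h_t$ is the support function of a set of the same kind. The velocity of a trajectory is $w_tn_t$, where $w_t\,dh_t(n_t)=h_0-h_1$. So $w_t$ vanishes exactly on $\Sigma_0^*\cap\Sigma_1^*$, which consists of stationary points. Hence $w_t$ has constant sign along every other trajectory. The derivative of the pulled-back metric is $2w_t\langle B_t\,\cdot,\cdot\rangle$, which is definite.
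\end{proof}

\begin{lemma}\label{indexthree}
Let $f$ be an isometry between neighborhoods of a common smooth point $x$ of $\Sigma_0^*$ and $\Sigma_1^*$, with $f(x)=x$ and $d_xf=\id$. Suppose that the shape operators $B_0,B_1$ at $x$ are distinct, and positive definite for the same normal $n$. Then $x$ is an isolated fixed point of $f^{-1}\circ\pi$, of index $3$.
\end{lemma}

\begin{proof}
View $\dS^3$ as a quadric in $\R^{3,1}$, and let $\xi$ be the orthogonal projection onto the tangent plane at $x$. Put $B=\frac12(B_0+B_1)$ and $\Delta=B_1-B_0$. For a unit vector $e=e(\theta)$ in this plane, put
\[
k_i=\langle B_ie,e\rangle,\qquad k=\langle Be,e\rangle,\qquad q=\langle\Delta e,e\rangle.
\]
A unit speed geodesic $c$ of $\Sigma_i^*$ satisfies $c''=-c+\langle B_ic',c'\rangle n_i$. If it leaves $x$ in the direction $e$, then $\xi(c(\rho))=\rho e+\frac16\rho^3(k_iB_ie-e)+O(\rho^4)$. So for $z=\exp_x(\rho e)\in\Sigma_0^*$,
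\[
\xi(f(z))-\xi(z)=\tfrac16\rho^3(k\Delta e+qBe)+O(\rho^4).
\]

The functions $h_t$ have the same $1$-jet at $x$. So $\Sigma_t^*$ has shape operator $B_t=(1-t)B_0+tB_1$ there. Its height in the direction $n$ is $\frac12\langle B_t\xi,\xi\rangle+O(|\xi|^3)$, and $\xi(n_t)=B_t\xi+O(|\xi|^2)$. The trajectory of $z$ therefore has $w_t=\frac12q\rho^2+O(\rho^3)$, and
\[
\xi(\pi(z))-\xi(z)=\tfrac12\rho^3qBe+O(\rho^4).
\]
Subtracting, $\xi(f(z))-\xi(\pi(z))$ has leading term $\frac16\rho^3(k\Delta e-2qBe)$. In the rotating frame $(e,e')$, the vector in parentheses has components $(-kq,\ \frac12kq'-qk')$, where primes denote derivatives in $\theta$.

The Gauss equation gives $\det B_0=\det B_1$. Since $B_0\neq B_1$ are positive definite, $\det\Delta<0$. Thus $q=a+b\cos2(\theta-\theta_0)$ with $|a|<b$, and $q$ has only simple zeros. The pair of components never vanishes, and it deforms through nonvanishing pairs to $(-q,q')$. This makes two positive turns, and the frame makes one more.
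\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $\Phi^*_{C_0,K}=\Phi^*_{C_1,K}$. As in \eqref{deff}, we get an orientation-preserving homeomorphism $f\colon\Sigma_0^*\to\Sigma_1^*$ that is an isometry off $C_0$. If $f$ preserves the shape operators, then on the upper sheet it agrees with an element of $G$. This element fixes $0,1,\infty$, so $C_0=C_1$.

Otherwise, compose $f$ with an element of $G$ so that Lemma~\ref{indexthree} applies at some point $x$. The two convex sets in $\HH^3$ are then tangent and on the same side of their common tangent plane. So they share an interior point, which we take as the origin. Fix a small disk $D$ around $x$ on which $f^{-1}\circ\pi$ has total index $3$. This total is unchanged if we move $\cC_1$ and $f$ by a small $g\in G$. By Lemmas~\ref{generic} and~\ref{qcnull}, we can do this so that $f$ has no fixed point in $\Sigma_0^*$.

Next we truncate. Intersect each $\cC_i$ with Euclidean balls of radii tending to $1$, and round off the edge by taking a regularized maximum of the two squared gauge functions. This gives sets as in Lemma~\ref{pencil}. Their support functions $h_i^j$ converge locally uniformly to $h_i$, and for large $j$ they equal $h_i$ on any given compact set disjoint from the cone over $C_i$. Transport $f$ by radial projection to a homeomorphism $f_j$ between the new dual surfaces, and let $\pi_j$ be the map of Lemma~\ref{pencil}. For large $j$, the map $H_j=f_j^{-1}\circ\pi_j$ still has total index $3$ in $D$.

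If $H_j(p)=p$, the caps of $p$ and $f_j(p)$ are nested. Such points cannot accumulate at a point $\zeta\in C_0$ as $j\to\infty$, since the two caps would shrink to the distinct points $\zeta$ and $f(\zeta)$. So for large $j$, near each fixed point $p$ of $H_j$, the map $f_j=f$ is an isometry, and $\pi_j(p)=f(p)\ne p$. By Lemma~\ref{pencil}, $d_pH_j$ is an orientation-preserving strict contraction or expansion. Hence $\det(\id-d_pH_j)>0$, and $p$ has index $1$.

The Lefschetz number of $H_j$ is $2$, so $H_j$ has exactly two fixed points. This is incompatible with a total index of $3$ in $D$.
\end{proof}

\section{Preliminaries II: Anti de Sitter geometry}

\subsection{The universal cover}
We refer to \cite{BS} for background. The universal cover of $\AdS^3$ is $\A=\D\times\R$, where $\D\subset\C$ is the Poincar\'e disk. In coordinates $(\xi,\tau)$, its metric is
\[
g_{\HH^2}-\cosh^2\!\rho\;d\tau^2,\qquad \rho=d_{\HH^2}(0,\xi).
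\]
The map $X=(\sinh\rho\,e^{i\arg\xi},\cosh\rho\,e^{i\tau})$ is a covering of the quadric $\langle X,X\rangle=-1$ in $\R^{2,2}=\C^2$. The metric is conformal to $g_{\mathbb S}-d\tau^2$, where $g_{\mathbb S}$ makes $\D$ a hemisphere. Its distance $\dsph$ satisfies $\cos\dsph(0,\xi)=1/\cosh\rho$. A point $p$ is in the causal future of $q$ if and only if $\tau(p)-\tau(q)\ge\dsph(\xi(p),\xi(q))$.

From here to Section~\ref{sec:rays}, $G$ is the group of isometries of $\A$ that preserve orientation and time orientation. It is connected. It acts on $\overline\D\times\R$, transitively on $\A$ and on the cylinder $\partial\A=\partial\D\times\R$. It contains the rotations $R_\theta(\xi,\tau)=(e^{i\theta}\xi,\tau)$ and the translations $T_s(\xi,\tau)=(\xi,\tau+s)$.

\subsection{Sheets}
We lift admissible sets to $\A$. The closed sheets $S^\pm\cup C$ become the graphs of functions $u^\pm$ on $\overline\D$, with $u^-<u^+$ on $\D$, and
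\begin{equation}\label{acausal}
|u^\pm(\xi)-u^\pm(\xi')|<\dsph(\xi,\xi')\qquad\text{for }\xi\ne\xi'.
\end{equation}
The weak inequality is standard. Equality would put a lightlike segment in the closed sheet, which is impossible because $C$ is acausal and the support planes are spacelike. We orient $C$ and both sheets using the projection $\xi$.

A Lipschitz path $c$ in a sheet $S$ has length $\ell(c)=\int|\dot c|$, where $|\dot c|^2=\langle\dot c,\dot c\rangle$. These lengths define the path metric $d_S$. Over a compact part of $S$, the support planes form a compact family of spacelike planes. So $d_S$ is locally bilipschitz to the Euclidean metric in $\xi$.

\begin{lemma}\label{speed}
For almost every $t$, the vector $\dot c(t)$ is tangent to every support plane at $c(t)$, and $|\dot c(t)|$ is the metric derivative of $c$ for $d_S$. In particular, isometries between sheets preserve $|\dot c|$ almost everywhere.
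\end{lemma}

\begin{proof}
A linear function defining a support plane at $c(t)$ has an extremum along $c$ at $t$. This gives the first claim wherever $c$ is differentiable. The metric derivative is at most $|\dot c(t)|$ at Lebesgue points of $|\dot c|$. For the reverse inequality, suppose that $\dot c(t)\neq0$, and take a smooth function $\phi$ with gradient $\dot c(t)/|\dot c(t)|$ at $c(t)$. Then $d\phi$ has norm $1$ on every support plane at $c(t)$, and norm $1+o(1)$ on support planes at nearby points. So $\phi$ is $(1+o(1))$-Lipschitz for $d_S$ near $c(t)$, which gives the inequality.
\end{proof}

\subsection{Time separation}
Given $q,p\in\A$, move $q$ to $(0,0)$ by an element of $G$, and write $p=(\xi,\tau)$. Put
\[
\delta(q,p)=\arccos(\cosh\rho\cos\tau)\qquad\text{if }\ \dsph(0,\xi)\le\tau\le\pi-\dsph(0,\xi).
\]
Put $\delta=0$ below this region and $\delta=\pi$ above it. The function $\delta$ is continuous and $G$-invariant. If $0<\delta(q,p)<\pi$, a future timelike geodesic of this length joins $q$ to $p$. The group $G$ acts transitively on pairs with a given value of $\delta$ in $(0,\pi)$.

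If $y\in S^-$ and $x\in S^+$, then $\delta(y,x)<\pi$. Indeed, when $y=(0,0)$, inequality \eqref{acausal} gives first $\tau<\pi/2$ on $C$, and then $\tau(x)<\pi-\dsph(0,\xi(x))$.

\section{Aligned points in AdS geometry}

The following proposition provides a substitute for normal rays. Its proof is given in Section~\ref{sec:rays}.

\begin{prop}\label{rays}
Every future sheet $S$ admits a continuous family of curves $\gamma_z\colon[0,\infty)\to\A$, for $z\in S$, with $\gamma_z(0)=z$ and the following properties.
\begin{itemize}
\item[(a)] Each $\gamma_z$ is causal, and $\tau$ increases strictly to $\infty$ along it.
\item[(b)] If $\gamma_{z_j}(s_j)$ converges to a point of $\partial\A$, then $z_j$ converges to the same point.
\item[(c)] Let $S'$ be any future sheet. If $z$ is strictly below $S'$, then $\gamma_z$ meets $S'$ at a single point $\pi(z)=\gamma_z(s(z))$, and $s(z)$ depends continuously on $z$ and on the position of $S'$. If $s>s_0>0$ along a Lipschitz path $c$ in $S$ from $z$ to $z'$, then
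\[
d_{S'}(\pi(z),\pi(z'))\le\lambda(s_0)\,\ell(c),
\]
where $\lambda(s_0)<1$ depends only on $s_0$.
\end{itemize}
\end{prop}

We call these curves \emph{rays}. The properties are invariant under $G$. The reflection $\tau\mapsto-\tau$ gives past-directed rays for past sheets.

Now let $f$ be as in Theorem~\ref{E}. Fix rays for the four sheets, and let the rays of $g\cC_1$ be the images under $g$ of those of $\cC_1$. Let $z\in\partial\cC_0$ with $f(z)\ne z$. We call $z$ \emph{outer} if $f(z)$ is on the ray from $z$, and \emph{inner} if $z$ is on the ray from $f(z)$. In either case we call $z$ \emph{aligned}. We prove analogues of Propositions~\ref{count} and~\ref{three}.

\begin{prop}\label{countads}
If $f$ has no fixed point in $\Sigma_0$, then it has exactly two aligned points.
\end{prop}

\begin{prop}\label{threeads}
If $\delta(f(y),f(x))>\delta(y,x)$ for some $x\in S_0^+$ and $y\in S_0^-$, then $gf$ has three distinct aligned points for some $g\in G$.
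\end{prop}

\subsection{Comparing rays at equal times}
We work on the future sheet; the past sheet is treated by reflection. Put
\[
\sigma(z)=\tau(f(z))-\tau(z),\qquad \bar\tau(z)=\max\bigl(\tau(z),\tau(f(z))\bigr).
\]
For $z\in S_0^+$, let $a_0(z)$ and $a_1(z)$ be the $\xi$-coordinates at time $\bar\tau(z)$ of the rays from $z$ and from $f(z)$. The map
\[
v=a_0-a_1\colon S_0^+\to\C
\]
is continuous, and it varies continuously when $f$ is replaced by $gf$. Its zeros are the outer points, the fixed points and the inner points, according as $\sigma$ is positive, zero or negative.

\begin{lemma}\label{limits}
Let $z\in S_0^+$ tend to $\zeta\in C_0$. If $\sigma(\zeta)>0$, then $|a_1(z)|\to1$ and $\limsup|a_0(z)|<1$. If $\sigma(\zeta)<0$, the same holds with the indices exchanged. If $\sigma(\zeta)=0$, then $a_0(z)\to\xi(\zeta)$ and $a_1(z)\to\xi(f(\zeta))$.
\end{lemma}

\begin{proof}
If $\sigma(\zeta)>0$, then $a_1(z)=\xi(f(z))$ near $\zeta$. If $|a_0(z)|$ tended to $1$ along a sequence, (b) would give $\tau(f(\zeta))=\tau(\zeta)$, a contradiction. The second case is symmetric. The third holds because rays are causal.
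\end{proof}

\begin{lemma}\label{slide}
Suppose that $z$ is strictly below $S_1^+$, that $\sigma(z)>0$, and that $\pi(z)\ne f(z)$. Then the arc of $\gamma_z$ between $\pi(z)$ and time $\tau(f(z))$ misses the vertical line through $f(z)$.
\end{lemma}

\begin{proof}
A point of $\gamma_z$ vertically above $f(z)$ comes after both ends of the arc. A point vertically below $f(z)$ comes before both. Finally, $f(z)$ itself is not on $\gamma_z$, since $\pi(z)\ne f(z)$.
\end{proof}

\begin{lemma}\label{indexone}
An aligned point is an isolated zero of $v$, of index $1$. In particular, $gf$ has an aligned point nearby for all $g$ near the identity.
\end{lemma}

\begin{proof}
By symmetry, we may assume that the point $x$ is outer. Write $d$ for the path metric of $S_0^+$. The map $h=f^{-1}\circ\pi$ is defined near $x$ and fixes $x$. By (c), there is $\lambda<1$ such that
\begin{equation}\label{attract}
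d(h(z),x)\le\lambda\,d(z,x)\qquad\text{for $z$ near $x$.}
\end{equation}
For small $\epsilon$, choose a compact subsurface $V$ that lies in the ball of radius $\epsilon$ around $x$ and contains the closed ball of radius $\lambda\epsilon$ in its interior. Then $h$ maps $V$ into its interior, with $x$ as its only fixed point. A high iterate of $h$ maps $V$ into a disk contained in $V$. So $h$ is nilpotent on reduced homology, and its Lefschetz number is $1$. Thus $x$ has fixed point index $1$.

Since $\xi\circ f$ is an oriented chart, $\xi\circ\pi-\xi\circ f$ has index $1$ at $x$. Now slide $\pi(z)$ along $\gamma_z$ to time $\tau(f(z))$. By Lemma~\ref{slide}, this deforms $\xi\circ\pi-\xi\circ f$ to $v$ without creating zeros on a punctured neighborhood of $x$.

The last assertion follows, because a zero of nonzero index persists and $\sigma\ne0$ near $x$.
\end{proof}

\subsection{Counting aligned points}

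\begin{proof}[Proof of Proposition~\ref{countads}]
Put $Z=e^\tau\xi$, which identifies $\partial\A$ with $\C^*$. Since $f$ has no fixed point, $Z-Z\circ f$ has a well-defined winding number $w$ along $C_0$. For $t\in[0,1]$, consider on $S_0^+$ the maps
\[
b_0=(1-t)a_0+te^{-\bar\tau}Z,\qquad b_1=(1-t)a_1+te^{-\bar\tau}Z\circ f.
\]
The conclusions of Lemma~\ref{limits} hold for $b_0$ and $b_1$, uniformly in $t$. If $\sigma(\zeta)=0$, then $\xi(\zeta)\ne\xi(f(\zeta))$. So in all three cases $b_0-b_1$ has no zero near $\zeta$, for any $t$. By compactness, it has no zero near $C_0$.

It follows that $v$ has winding number $w$ along curves close to $C_0$. By Lemma~\ref{indexone}, $S_0^+$ contains exactly $w$ aligned points.

The reflection $\tau\mapsto-\tau$ replaces $Z$ by $1/\overline Z$ on $\partial\A$. So the number of aligned points in $S_0^-$ is the winding number of the complex conjugate of
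\[
\frac1Z-\frac1{Z\circ f}=-\frac{Z-Z\circ f}{Z\cdot(Z\circ f)}.
\]
Both $Z$ and $Z\circ f$ wind once along $C_0$. So this number is $2-w$.
\end{proof}

\subsection{Producing three aligned points}

\begin{proof}[Proof of Proposition~\ref{threeads}]
\emph{Step 1: two outer points.} The continuous function $s\mapsto\delta(\gamma_y(s),\gamma_x(s))$ starts at $\delta(y,x)$, and it equals $\pi$ for large $s$. So it takes the value $\delta(f(y),f(x))\in(0,\pi)$ at some $s>0$. After composing $f$ with an element of $G$, we have $f(x)=\gamma_x(s)$ and $f(y)=\gamma_y(s)$. Choose coordinates in which these two points lie on the axis $\xi=0$.

Then $x$ and $y$ are outer for every $R_\theta f$. Replacing $f$ by $R_\theta f$ leaves $\sigma$ and $a_0$ unchanged and multiplies $a_1$ by $e^{i\theta}$.

\emph{Step 2: there is a point $z_+\ne x$ in $S_0^+$ with $|a_0(z_+)|<|a_1(z_+)|$.} Let $\pi_\theta$ and $h_\theta$ be the maps $\pi$ and $h$ associated with $R_\theta f$. By (c) and compactness, \eqref{attract} holds for all $h_\theta$ on a single small closed disk $B$ around $x$, on which $\sigma>0$. Let $z_+$ be a point of $\partial B$ nearest to $x$. Then $h_\theta(z_+)$ lies in the interior of $B$ for every $\theta$. Hence the loop
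\[
\theta\longmapsto\xi\bigl(f(h_\theta(z_+))\bigr)-\xi(f(z_+))=e^{-i\theta}\xi(\pi_\theta(z_+))-a_1(z_+)
\]
is contractible in $\C^*$. By Lemma~\ref{slide}, it is homotopic in $\C^*$ to the loop $e^{-i\theta}a_0(z_+)-a_1(z_+)$. This forces $|a_0(z_+)|<|a_1(z_+)|$.

In the same way we obtain a point $z_-\ne y$ on the past sheet.

\emph{Step 3: a third zero.} Choose small closed disks $B_+\ni x$ and $B_-\ni y$, with these points in their interiors, that miss $z_\pm$. Replace $f$ by $T_\eta f$, where $\eta$ is small and chosen so that $\sigma$ is not identically zero on $C_0$. The inequalities of Step 2 persist. By Lemma~\ref{indexone} and compactness, every $R_\theta f$ still has an aligned point in the interior of each of $B_+$ and $B_-$.

Reflecting if necessary, assume that $\sigma(\zeta)<0$ for some $\zeta\in C_0$. By Lemma~\ref{limits}, $|a_0|>|a_1|$ near $\zeta$. The set $S_0^+\setminus B_+$ is connected and contains $z_+$. So it contains a point $z$ with $|a_0(z)|=|a_1(z)|$. For a suitable $\theta$, this point is aligned or fixed for $R_\theta f$.

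If $z$ is fixed, compose with a small element of $G$ that moves $z$ along its ray. Then $z$ is outer, and the two other aligned points persist by Lemma~\ref{indexone}.
\end{proof}

\section{Proofs of Theorems~\ref{D} and \ref{E}}

\begin{proof}[Proof of Theorem~\ref{E}]
The map $f$ is locally Lipschitz on the sheets. Its graph over $C_0$ is rectifiable, because the meridians are Lipschitz graphs over $\partial\D$ and $f$ is monotone. By Lemma~\ref{generic}, $gf$ has no fixed point in $\Sigma_0$ for almost every $g\in G$. Having three aligned points is an open condition on $g$, by Lemma~\ref{indexone}. So Propositions~\ref{countads} and~\ref{threeads}, applied to $f$ and to $f^{-1}$, give
\begin{equation}\label{separation}
\delta(f(y),f(x))=\delta(y,x)\qquad\text{for all }x\in S_0^+,\ y\in S_0^-.
\end{equation}

Fix $x\in S_0^+$, and let $y\in S_0^-$ be vertically below it, so that $0<\delta(y,x)<\pi$. Use polar coordinates $(t,\omega)\in(0,\pi)\times\HH^2$ around $y$ and around $f(y)$. In these coordinates the metric is $-dt^2+\sin^2\!t\,g_{\HH^2}$. Near $x$ and $f(x)$, the two future sheets are Lipschitz graphs over open subsets of $\HH^2$. By \eqref{separation}, $f$ preserves $t$. Along a Lipschitz path $c$ we have
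\[
\sin^2\!t\,|\dot\omega|^2=|\dot c|^2+\dot t^2.
\]
By Lemma~\ref{speed}, the map induced by $f$ on the coordinate $\omega$ preserves lengths. It is therefore locally the restriction of an orientation-preserving isometry of $\HH^2$. So $f$ agrees near $x$ with an element of $G$.

This element is unique, because an element of $G$ is determined by its $1$-jet along a spacelike plane at one point. Since $S_0^+$ is connected, $f$ agrees with a single $g^+\in G$ on $S_0^+$. Similarly, it agrees with some $g^-$ on $S_0^-$. The two coincide on $C_0$, which projects onto both factors of $\RP^1\times\RP^1$. So they define the same isometry of $\AdS^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $K\le-1$ and $C\in\QC(\Ein^{1,1})$. The two surfaces of curvature $K$ spanning $C$ bound an admissible set, unless $K=-1$ and $C$ is the diagonal. Their isometric parametrizations extend to homeomorphisms onto the closed sheets \cite[Proposition 6.4, Theorem 7.1 and Proposition 7.2]{BDMS}.

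Suppose that $\Psi_{C_0,K}=\Psi_{C_1,K}$ and that both sets are admissible. Then formula \eqref{deff} defines a map $f$ as in Theorem~\ref{E}. So $f$ is the restriction of an element of $\PSL(2,\R)\times\PSL(2,\R)$. This element fixes $(0,0)$, $(1,1)$ and $(\infty,\infty)$, so $C_0=C_1$.

Suppose now that $K=-1$, that $C_0$ is the diagonal, and that $C_1$ is not. Then $\Psi_{C_1,-1}=\id$, and we obtain an involution of $\Sigma_1$ that exchanges the sheets isometrically and fixes $C_1$ pointwise. Apply Theorem~\ref{E} to its composition with $\tau\mapsto-\tau$. It follows that the involution extends to a nontrivial projective transformation. The connected set $C_1$ lies in one of its eigenspaces, and so in a plane. A normalized acausal meridian contained in a plane is the diagonal, which is a contradiction.

Finally, let $K<-1$ and $K^*=-K/(K+1)$. Polar duality exchanges the future and past $K$-surfaces with the past and future $K^*$-surfaces. It takes third fundamental forms to induced metrics, and it extends by the identity on $C$ \cite[Section 8.3]{BDMS}. Hence $\Psi^*_{C,K}=(\Psi_{C,K^*})^{-1}$, and $\Psi^*_{\cdot,K}$ is injective as well.
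\end{proof}

\section{Construction of the rays}\label{sec:rays}

We now prove Proposition~\ref{rays}. Let $S$ be the future sheet of an admissible set. Choose a point $P\in S$ with a unique support plane, and choose coordinates in which $P=(0,0)$ and this plane is $\{\tau=0\}$. Put
\[
\psi=-\langle P,X\rangle=\cosh\rho\cos\tau.
\]
By \eqref{acausal}, $\cos\tau$ is bounded below by a positive constant on $S$. So $\psi$ is proper on $S$.

\subsection{Smooth sheets}
Suppose first that $S$ is smooth. Let $n$ be its future unit normal, and decompose the Killing field $\partial_\tau$ along $S$ as $Y+Nn$, with $Y$ tangent. Convexity gives $\langle\nabla_wn,w\rangle\le0$, $\langle P,n\rangle\ge0$ and $\tau\le0$. Acausality gives $\psi\ge1$. With $\nabla\psi$ denoting the gradient on $S$, we claim that
\begin{gather}
\langle\nabla_wY,w\rangle\ge0,\qquad \operatorname{Hess}\psi(w,w)\ge|w|^2,\qquad d\psi(Y)\ge0,\label{est1}\\
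\psi^2-1\le|\nabla\psi|^2\le N^2.\label{est2}
\end{gather}
Indeed, the Killing equation gives $\langle\nabla_wY,w\rangle=-N\langle\nabla_wn,w\rangle$. Next,
\begin{gather*}
\operatorname{Hess}\psi(w,w)=\psi|w|^2-\langle\nabla_wn,w\rangle\langle P,n\rangle,\\
d\psi(Y)=-\cosh\rho\sin\tau+N\langle P,n\rangle,\qquad
|\nabla\psi|^2=\psi^2-1+\langle P,n\rangle^2.
\end{gather*}
This proves everything except the upper bound in \eqref{est2}. For that, put $b=N/\cosh\rho$. The horizontal and vertical components of a unit tangent vector $w$ have norm at most $b$. So
\[
|d\psi(w)|\le b\bigl(\sinh\rho\,|\cos\tau|+|\sin\tau|\bigr)\le b\cosh\rho=N.
\]

Let $\epsilon(s)=\frac12\tanh s$, and let $\varphi_s$ be the flow on $S$ of the time-dependent field $-Y-\epsilon(s)\nabla\psi$. Along this flow, $\dot\psi\le-\epsilon(\psi^2-1)$. So the flow preserves the compact sublevel sets of $\psi$ and exists for all $s\ge0$. Integrating this inequality and \eqref{est1} gives
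\begin{equation}\label{flow}
\frac{\psi-1}{\psi+1}\bigl(\varphi_s(z)\bigr)\le\frac1{\cosh s},\qquad \|d\varphi_s\|^2\le\frac1{\cosh s}.
\end{equation}

Define $\gamma(z,s)=\gamma_z(s)=T_s(\varphi_s(z))$. Its velocity is the image under $T_s$ of $Nn-\epsilon\nabla\psi$, which is future timelike by \eqref{est2}. For a vector $(w,a)$ tangent to $S\times[0,\infty)$, the Lorentzian square norm of $d\gamma(w,a)$ is
\[
|d\varphi_s(w)-a\epsilon\nabla\psi|^2-a^2N^2\le\bigl(|d\varphi_s(w)|+\epsilon N|a|\bigr)^2-a^2N^2\le\frac{|d\varphi_s(w)|^2}{1-\epsilon^2}.
\]
Combining this with \eqref{flow}, we get
\begin{equation}\label{key}
\langle d\gamma(w,a),d\gamma(w,a)\rangle\le\lambda(s)^2|w|^2,\qquad \lambda(s)^2=\frac{4\cosh s}{3\cosh^2s+1}.
\end{equation}
The function $\lambda$ is decreasing, and $\lambda(s)<1$ for $s>0$.

\subsection{General sheets}
In an affine chart, approximate the closure of the admissible set by smooth convex bodies. Their tangent planes at points converging to $z\in S$ accumulate only on support planes at $z$. So, after passing to a subsequence, their boundaries contain smooth spacelike graphs $S^j$ over concentric disks exhausting $\D$, whose distance in $\tau$ from $S$ tends uniformly to $0$. Moving the bodies by isometries that tend to the identity, we arrange that $S^j$ is tangent to $\{\tau=0\}$ at $P$.

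For each $R$ and all large $j$, the set $\{\psi\le R\}\cap S^j$ is compact in the interior of $S^j$ and lies in a compact subset of $\A$ independent of $j$. The construction above applies to it, and gives maps $\varphi^j$ and $\gamma^j$ satisfying \eqref{flow} and \eqref{key}.

Identify all these surfaces with their projections to $\D$. On compact sets, their metrics are uniformly comparable to the Euclidean metric, and the functions $N$ are uniformly bounded. Also $|Y|\le N$. So the maps $\varphi^j$ are equi-Lipschitz in $(z,s)$ on compact sets. A subsequence converges locally uniformly to a family of maps $\varphi_s\colon S\to S$ that satisfies the first inequality in \eqref{flow}. Put $\gamma_z(s)=T_s(\varphi_s(z))$.

\begin{proof}[Proof of Proposition~\ref{rays}]
(a) The curve $\gamma_z$ is a limit of future timelike curves, so it is causal. It is injective because $\gamma_z(s)\in T_sS$. Hence $\tau$ increases strictly along it, and clearly $\tau\to\infty$.

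(b) By \eqref{flow} and the properness of $\psi$, we must have $s_j\to0$. So the limit of $\gamma_{z_j}(s_j)$ lies in $C$. It is in the causal future of every accumulation point of $z_j$ in $S\cup C$. By \eqref{acausal}, the two points are equal.

(c) Let $S'$ be the graph of $u'$. By (a) and \eqref{acausal}, the function $\tau-u'\circ\xi$ increases strictly to $\infty$ along each ray. This gives the existence, uniqueness and continuity of $s(z)$.

Let $c^j$ be the path in $S^j$ with the same projection as $c$. For almost every $t$, the tangent planes at $c^j(t)$ accumulate on support planes at $c(t)$, all of which contain $\dot c(t)$ by Lemma~\ref{speed}. Hence $\dot c^j(t)\to\dot c(t)$, and $\ell(c^j)\to\ell(c)$ by dominated convergence.

For large $j$, the curve $\gamma^j(c^j(t),\cdot)$ meets $S'$ at a parameter $s^j(t)$, and $s^j(t)\to s(c(t))$ uniformly. In particular $s^j>s_0$. The function $s^j$ is Lipschitz, since $\gamma^j$ is smooth, its curves are timelike, and $u'$ is $1$-Lipschitz for $\dsph$. By \eqref{key}, the path $t\mapsto\gamma^j(c^j(t),s^j(t))$ in $S'$ has length at most $\lambda(s_0)\ell(c^j)$. Its endpoints converge to $\pi(z)$ and $\pi(z')$. Letting $j\to\infty$ gives the inequality.
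\end{proof}

\section{Jordan curves of positive area}

Conformal welding does not determine a curve of positive area, as one sees by deforming the complex structure on the curve. The same happens here, although we must now also deform the complement to compensate.

\begin{prop}\label{sharp}
Let $K\in[-1,0)$, and let $C\subset\CP^1$ be a normalized Jordan curve of positive area. There is a quasiconformal map $w$ fixing $0,1,\infty$ such that $w(C)\ne C$ and $\Phi_{w(C),K}=\Phi_{C,K}$.
\end{prop}

\begin{proof}
We first check that the maps \eqref{comparison} vary continuously. Let $w_j\to w$ be normalized quasiconformal maps converging uniformly, and put $C_j=w_j(C)$ and $C'=w(C)$. Fix one side of the curves. Then $c_{C_j}$ is the boundary map of $q_j=V_j^{-1}\circ r_j\circ U_j$, where $r_j$ is the retraction onto $\cC_K(C_j)$. Define $q$ in the same way for $C'$.

The $q_j$ are normalized quasi-isometries with uniform constants \cite[Proposition 3.11 and Remark 3.12]{BDMS}. The Riemann maps $U_j$ converge by Rad\'o's theorem \cite[Theorem 2.11]{Pom}. The convex sets converge, and so do their retractions and the path metrics on their boundaries \cite[Section 3.3, Lemmas 4.4 and 4.6]{BDMS}. Hence $d(q_j(a),q_j(b))\to d(q(a),q(b))$ for all $a,b$.

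Normalized uniform quasi-isometries are pointwise bounded, and their convergence on a dense set implies uniform convergence of their boundary maps \cite[Lemmas 4.8 and 4.9]{BDMS}. So every subsequential limit of $c_{C_j}$ is the composition of $c_{C'}$ with the boundary map of an isometry. By normalization, this isometry is trivial. Thus $c_{C_j}\to c_{C'}$ uniformly.

Now let $\mathcal Q$ be a compact set of normalized, uniformly quasisymmetric maps containing all the maps $(c^\pm_{C'})^{-1}\circ c^\pm_C$, as $C'$ ranges over normalized Jordan curves. Let $E$ be the Douady--Earle extension \cite{DE}. For $q^\pm\in\mathcal Q$, let $\nu(q^+,q^-)$ be the Beltrami coefficient that equals $1/2$ on $C$ and equals the coefficient of $E(q^\pm)\circ(U_C^\pm)^{-1}$ on the two sides of $C$. By \cite{DE}, these coefficients are uniformly bounded away from $1$ and depend continuously on $q^\pm$ in $L^1(\CP^1)$. So their closed convex hull $\mathcal B$ in $L^1$ is compact.

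For $\nu\in\mathcal B$, let $w^\nu$ be the normalized quasiconformal map with coefficient $\nu$. It depends continuously on $\nu$ \cite[Chapter 5]{AIM}. Put
\[
C'=w^\nu(C),\qquad q^\pm=(c^\pm_{C'})^{-1}\circ c^\pm_C.
\]
By the first part of the proof, $\nu\mapsto\nu(q^+,q^-)$ is a continuous map of $\mathcal B$ to itself. By Schauder's theorem, it has a fixed point $\nu$. Put $w=w^\nu$.

The maps $(U^\pm_{C'})^{-1}\circ w\circ U^\pm_C$ and $E(q^\pm)$ are normalized and have the same coefficient, so they are equal. On the boundary, this reads
\[
w\circ\partial V^\pm_{C,K}=\partial V^\pm_{C',K}.
\]
Hence $\Phi_{C',K}=\Phi_{C,K}$. If $C'=C$, then $w$ is the identity on $C$, and so $\nu=0$ almost everywhere on $C$. This is impossible, since $\nu=1/2$ there and $C$ has positive area.
\end{proof}

\section{Parametrized and equivariant versions of the main theorems}

\subsection{Parametrized quasicircles}
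To a parametrized quasicircle $p\colon\RP^1\to C$, taken up to ambient isometry, \cite[Section 10]{BDMS} associates the pair $v^\pm=(\partial V^\pm_{C,K})^{-1}\circ p$ in $\cT\times\cT$, and shows that every pair occurs. Theorems~\ref{A} and~\ref{D} show that this correspondence is bijective in both geometries. Indeed, normalize $p$ at $0,1,\infty$. Then $v^-\circ(v^+)^{-1}$ is the gluing map, so it determines $C$, and $p=\partial V^+_{C,K}\circ v^+$.

\subsection{Compact quotients}

\begin{proof}[Proof of Corollary~\ref{F}]
(1) Suppose that the boundaries of two such domains are isometric as marked surfaces. Lift the two isometries to equivariant isometries $f^\pm\colon S_0^\pm\to S_1^\pm$. We claim that both extend continuously to the equivariant homeomorphism $C_0\to C_1$ between the limit curves.

In the model $\AdS^3=\PSL(2,\R)$, the holonomy acts by $M\mapsto AMB^{-1}$, where $(A,B)$ ranges over the image of a pair of Fuchsian representations \cite{Mes}. Along a sequence converging to a point of the boundary of the group, rescalings of $A$ and $B^{-1}$ subconverge to matrices $A_\infty$ and $B_\infty$ of rank one. If $M$ is in a sheet, then $A_\infty MB_\infty\ne0$, because $M$ is not orthogonal to any point of the limit curve. So $AMB^{-1}$ converges to the corresponding point of the limit curve, uniformly for $M$ in a compact fundamental domain. This proves the claim.

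By Theorem~\ref{E}, the maps $f^\pm$ extend to an isometry of $\AdS^3$. It conjugates the holonomies, so the marked spacetimes are isometric. If one of two convex cores is flat, we normalize the curves at three corresponding points and use Theorem~\ref{D} instead.

(2) The universal cover of $M_i$ is a closed convex subset of $\HH^3$ with nonempty interior, on which a convex cocompact group acts cocompactly. A lift of the given homeomorphism is a quasi-isometry, so it extends to a homeomorphism of the limit sets. Unless these sets are finite, the extension is the restriction of a quasiconformal map, by Marden's isomorphism theorem \cite{Mar}, and the limit sets have zero area \cite{Ahl}. By Lemma~\ref{null} and Theorem~\ref{B}, the lift agrees on $\Sigma_0$ with an isometry of $\HH^3$. This isometry is equivariant, because it is determined by its restriction to $\Sigma_0$. It therefore descends to an isometry $M_0\to M_1$.
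\end{proof}

\end{document}
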